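\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\def\CH{\mathrm{CH}}
\def\Br{\mathrm{Br}}
\def\Nrd{\mathrm{Nrd}}
\def\hgt{\mathrm{ht}}
\def\dv{\mathrm{div}}
\def\ord{\mathrm{ord}}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\PP{\mathbf P}
\def\cO{\mathcal O}
\def\loc{_{(\ell)}}
\def\ov{\overline}

\title[Zero-cycles on homogeneous spaces]{A finiteness theorem for zero-cycles on homogeneous spaces over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a global field of characteristic $p>0$. We prove that the Chow group of zero-cycles of a smooth compactification of any homogeneous space of a connected linear $k$-group, with arbitrary stabilizers, is finitely generated up to a $p$-group of finite exponent. The same holds for iterated fibrations in such spaces and for smooth cubic hypersurfaces of any dimension at least $2$. For cubic hypersurfaces and $p\geq5$, the Chow group itself is finitely generated. These results follow from a criterion that deduces finiteness over $k$ from vanishing over fields of cohomological dimension $1$. The criterion has a relative form over an arbitrary base, and it gives cases of Bass's conjecture for one-cycles over finite fields.
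\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The purpose of this article is to show that the Chow group of zero-cycles of a compactified homogeneous space over a global function field is finitely generated, away from the characteristic. No hypothesis is made on the dimension, on the stabilizers, on the reduction, or on the existence of a rational point.

We fix some notation. Throughout, $k$ is the function field of a curve over a finite field of characteristic $p$. For a proper variety $X$ over a field, $A_0(X)$ is the kernel of the degree map $\CH_0(X)\to\Z$. An abelian group is \emph{finite up to $p$-torsion} if it is the direct sum of a finite group and a $p$-group of finite exponent. A \emph{compactified homogeneous space} is a smooth projective variety with a dense open subset that is a homogeneous space of a smooth connected linear algebraic group. The action need not extend to the compactification, and the stabilizers may be disconnected or non-reduced. Our main result is the following.

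\begin{thm}
Let $X$ be a smooth projective geometrically integral $k$-variety of one of the following kinds:
\begin{itemize}
\item[(a)] a compactified homogeneous space;
\item[(b)] a cubic hypersurface of dimension at least $2$;
\item[(c)] the top of a chain $X=X_r\to\dots\to X_0$ of smooth projective varieties, where $X_0$ is of type \textup{(a)} or \textup{(b)} or is a geometrically rational surface, and the fibres of each $X_{i+1}\to X_i$ over a dense open subset are compactified homogeneous spaces.
\end{itemize}
Then $A_0(X)$ is finite up to $p$-torsion. In case \textup{(b)} with $p\geq5$, the group $A_0(X)$ is finite.
\end{thm}

Case (c) contains conic bundles, quadric bundles and Severi--Brauer bundles over $\PP^n_k$, for every $n$. The $p$-primary part often vanishes for elementary reasons, and then $\CH_0(X)$ is finitely generated: see the examples in Section \ref{others}.

This theorem belongs to a line of work on the arithmetic of homogeneous spaces. Their Brauer group is described by explicit complexes of Galois modules when the stabilizers are connected (Demarche \cite{De}). Over number fields it governs strong approximation for connected stabilizers (Borovoi--Demarche \cite{BD}) and the approximation of local zero-cycles for arbitrary stabilizers (Harpaz--Wittenberg \cite{HW}; see also \cite{LW}). Such theorems describe the image of global objects in local ones, and they do not bound the group $A_0(X)$ itself. That group should be finite, by the form of Bass's conjecture which predicts that Chow groups of regular schemes of finite type over $\Z$ are finitely generated. The classical results in this direction concern rational surfaces (Bloch \cite{Bl}, Colliot-Th\'el\`ene \cite{CT83}) and certain fibrations over a curve (\cite{CTSk}, \cite{PS}, \cite{Fr}). Section \ref{comparison} gives a fuller comparison.

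The theorem is deduced from a general criterion (Theorem \ref{criterion}): \emph{if $A_0(X_F)[1/p]=0$ for every perfect field $F\supset k$ of cohomological dimension at most $1$, then $A_0(X)$ is finite up to $p$-torsion.} The hypothesis implies that a generic zero-cycle of degree zero dies in a finite tower built from function fields of Severi--Brauer varieties. We show that each stage of such a tower loses only finitely many zero-cycles, whatever its base.

Along the way we obtain results on fibrations $Z\to Y$ in homogeneous spaces over an \emph{arbitrary} smooth projective base. The cokernel of $\CH_0(Z)\to\CH_0(Y)$ is always finite up to $p$-torsion (Corollary \ref{corcoker}). So is the kernel, if the generic fibre has a zero-cycle of degree $1$, and there is an analogous statement for one-cycles over finite fields (Theorem \ref{relative}).

These results fall short of the full conjecture in two ways. We do not treat number fields, and we do not control the $p$-primary part in general. Remark \ref{limits} says where the proof stops.

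\section{Preliminaries on towers of fields}

All fields have characteristic $p$, all schemes are separated, and $\ell\neq p$ is a prime. We write $A\loc=A\otimes\Z\loc$. A field is \emph{small} if it is perfect of cohomological dimension at most $1$. It is \emph{$\ell$-special} if it is perfect and its absolute Galois group is a pro-$\ell$-group. An $\ell$-special field is infinite and contains $\mu_\ell$, and each of its finite extensions is a chain of extensions of degree $\ell$. By Sylow theory, every field has an \emph{$\ell$-closure}: an $\ell$-special algebraic extension which is a union of finite extensions of degree prime to $\ell$. Passing to an $\ell$-closure is injective on $\CH_*(-)\loc$.

We use freely that a zero-cycle on a smooth variety can be moved into any dense open subset. We also use the following results.
\begin{itemize}
\item[(G)] (Gabber, \cite[Theorem 2.1]{IT}.) Let $T$ be an integral projective scheme over a field $K$. There are a finite extension $K'/K$, a smooth projective integral $K'$-variety $T'$, and a surjective generically finite $K$-morphism $T'\to T$ of degree prime to $\ell$.
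\item[(MS)] (Merkurjev--Suslin, \cite{MS}.) If $\mu_\ell\subset E$, then $\Br(E)[\ell]$ is generated by symbol algebras $(a,b)$ of degree $\ell$. If moreover $\mathrm{cd}_\ell(E)\leq2$, the reduced norm of such an algebra is surjective.
\item[(S)] (Steinberg, Springer, \cite[III.2.3 and III.2.4]{Se}.) Over a small field $F$, every homogeneous space of a connected linear group has a rational point. For a smooth linear group $H$, the map $H^1(F,H)\to H^1(F,\pi_0(H))$ is bijective. A surjection of smooth linear groups induces a surjection on $H^1(F,-)$.
\end{itemize}

\subsection{The height of a scheme}

\begin{defi}
A \emph{tower} of length $r$ over a field $K$ is a chain $K=K_0\subset\dots\subset K_r$ in which each $K_{i+1}$ is either a finite extension of $K_i$ of degree prime to $\ell$, or (if $\mu_\ell\subset K_i$) the function field of the Severi--Brauer variety of a symbol algebra of degree $\ell$ over $K_i$. The \emph{height} $\hgt(W)$ of a $K$-scheme $W$ of finite type is the least $r$ such that $W(K_r)\neq\emptyset$ for some tower of length $r$. It is $\infty$ if there is no such tower.
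\end{defi}

\begin{lem}\label{closure}
Every field $K$ has a small $\ell$-special extension $K_\infty$ such that each finite subset of $K_\infty$ lies in a tower over $K$ contained in $K_\infty$. In particular, a $K$-scheme of finite type that has a point over every small extension of $K$ has finite height.
\end{lem}

\begin{proof}
Starting from $K$, alternate two operations: pass to an $\ell$-closure; then adjoin, by transfinite induction, the function fields of the Severi--Brauer varieties of all symbol algebras over that field. Let $K_\infty$ be the union. The property concerning finite subsets is preserved by increasing unions. It is also preserved by each elementary step, since such a step is defined by finitely many elements. The field $K_\infty$ is an increasing union of $\ell$-special fields, so it is $\ell$-special. All its symbol algebras split, so $H^2(K_\infty,\Z/\ell)=0$ by (MS), and $K_\infty$ is small.
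\end{proof}

\begin{lem}\label{height}
\begin{enumerate}
\item For any field extension $L/K$, we have $\hgt(W_L)\leq\hgt(W)$.
\item Let $W\to S$ be of finite type, with $S$ integral noetherian, and suppose that the generic fibre has height at most $r$. Then all fibres over a dense open subset have height at most $r$.
\item If moreover $W\to S$ is proper and $S$ is regular, then all fibres have height at most $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A tower $(K_i)$ over $K$ embeds into a tower $(L_i)$ over $L$ of the same length. For a finite step, take a residue field of $K_{i+1}\otimes_{K_i}L_i$ of degree prime to $\ell$ over $L_i$. For a Severi--Brauer step, extend scalars.

(2) We argue by induction on $r$, the case $r=0$ being clear. After shrinking $S$, the first step of the tower is the function field of an integral scheme $S'$ which is either finite flat of degree prime to $\ell$ over $S$, or a Severi--Brauer scheme of a symbol algebra. By induction, the fibres of $W\times_SS'$ have height at most $r-1$ over a dense open $S''\subset S'$. In the finite case, shrink $S$ until $S''=S'$. Every point of $S$ then has a preimage of residue degree prime to $\ell$. In the other case, shrink $S$ until $S''$ meets every fibre of $S'\to S$, and use the generic points of these fibres.

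(3) Using a regular system of parameters, we reduce to the case where $S$ is the spectrum of a discrete valuation ring $\cO$. Let $(K_i)$ be a tower over its fraction field with $W(K_r)\neq\emptyset$. We construct local inclusions of complete discrete valuation rings $\widehat\cO=\cO_0\subset\dots\subset\cO_r$, with $K_i\subset\mathrm{Frac}(\cO_i)$, whose residue fields $\kappa_i$ form a tower.

For a finite step, proceed as in (1). The residue degree divides the degree, so it is prime to $\ell$. For the step defined by $(a,b)$, first adjoin to $\cO_i$ an $\ell$-th root of a uniformizer. This does not change the residue field, and $(a,b)$ becomes isomorphic to a symbol algebra $(u,v)$ with $u,v$ units. Take for $\cO_{i+1}$ the completed local ring of the Severi--Brauer scheme of $(u,v)$ at the generic point of its closed fibre.

By properness $W(\cO_r)\neq\emptyset$, hence $W(\kappa_r)\neq\emptyset$.
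\end{proof}

\subsection{Application to norms on curves}

The next lemma is used only in Section \ref{homog}.

\begin{lem}\label{norms}
Let $F$ be a small $\ell$-special field, $C$ a smooth projective connected $F$-curve, and $B\subset C$ a finite set of closed points. Let $W$ be an $F(C)$-scheme of finite height, and let $g\in F(C)^*$ be a unit at $B$. Then there are an integer $m$ prime to $\ell$, finite covers $C_j\to C$ by smooth projective connected curves with $W(F(C_j))\neq\emptyset$, and functions $g_j\in F(C_j)^*$ that are units above $B$, such that
$$g^m=\prod_jN_{C_j/C}(g_j)\,.$$
\end{lem}

\begin{proof}
Put $E=F(C)$ and argue by induction on $r=\hgt(W)$, for all $(C,B,W,g)$ at once. The case $r=0$ is trivial. If the first step of the tower is a finite extension $E_1/E$, write $g^{[E_1:E]}=N_{E_1/E}(g)$ and apply the induction hypothesis over $E_1$.

Otherwise the first step is the function field of the Severi--Brauer variety $P$ of an algebra $A$ of degree $\ell$. If $E'/E$ splits $A$, every dense open subset of $P$ has an $E'$-point, so $\hgt(W_{E'})\leq r-1$ by Lemma \ref{height}(1) and (2). In particular $A$ is a division algebra. It suffices to find $x\in A^*$ with $\Nrd(x)=g$ whose reduced characteristic polynomial is integral at $B$. Indeed, a maximal subfield $E'$ containing $x$ then splits $A$, we have $g=N_{E'/E}(x)$, and $x$ is a unit above $B$.

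As $\mathrm{cd}_\ell(E)\leq2$, there is $x_0\in A^*$ with $\Nrd(x_0)=g$. At a place $v\in B$ where the completion $A_v$ is a division algebra, every element of reduced norm $g$ is integral. At any other $v\in B$, identify $A_v$ with $M_\ell(E_v)$. Then $x_0^{-1}\,\mathrm{diag}(g,1,\dots,1)$ lies in $\mathrm{SL}_\ell(E_v)$, so it is a product of commutators. By weak approximation in the vector space $A$, these elements can be simultaneously approximated by a product $y$ of commutators in $A^*$. Integrality is an open condition, so $x=x_0y$ works.
\end{proof}

\section{Curves that split a Brauer class}

Let $S$ be a scheme of finite type over a finite field and $\alpha\in\Br(S)[\ell]$. An integral curve $C\subset S$ is \emph{split} if $\alpha$ vanishes in the Brauer group of its function field. Put
$$Q(S,\alpha):=\CH_1(S)\big/\big(\ell\,\CH_1(S)+\langle\text{split curves}\rangle\big)\,.$$
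This $\F_\ell$-vector space is covariant for proper morphisms, because a curve with a split cover of degree prime to $\ell$ is itself split. For $T\subset S$ closed there is an exact sequence
\begin{equation}\label{locQ}
Q(T,\alpha)\to Q(S,\alpha)\to Q(S\smallsetminus T,\alpha)\to0\,.
\end{equation}
The main result of this section is the following.

\begin{theo}\label{Qfinite}
The group $Q(S,\alpha)$ is finite.
\end{theo}

We begin with surfaces. What matters is that the bound below does not depend on the Picard group of the surface.

\begin{prop}\label{surface}
Let $\Sigma$ be a smooth projective surface over a finite field, $D\subset\Sigma$ a reduced curve with $r$ irreducible components, and $\alpha\in\Br(\Sigma\smallsetminus D)[\ell]$. Then $\dim Q(\Sigma\smallsetminus D,\alpha)\leq r$.
\end{prop}

\begin{proof}
Let $\widetilde D_1,\dots,\widetilde D_r$ be the normalizations of the components of $D$. Let $\chi_i$ be the residue of $\alpha$ along the $i$-th component. It is a character with values in $\Z/\ell$ of the absolute Galois group of the function field of $\widetilde D_i$. Choose a finite set $B\subset D$ that meets every component and contains the singular points of $D$ and the images of the ramification points of the $\chi_i$. Choose a modulus $\mathfrak m$ on $\coprod\widetilde D_i$ whose support is the preimage of $B$, and which is divisible by the conductors of the $\chi_i$ and by the conductor of the normalization of $D$. By class field theory, $P\mapsto\chi_i(\mathrm{Frob}_P)$ defines a homomorphism, still written $\chi_i$, on the ray class group of $\widetilde D_i$ modulo $\mathfrak m$.

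The group of divisors $\Gamma$ on $\Sigma$ with support disjoint from $B$ surjects onto $\mathrm{Pic}(\Sigma)$, hence onto $Q(\Sigma\smallsetminus D,\alpha)$. On this group consider the homomorphism
$$o(\Gamma):=\big(\chi_i(\Gamma|_{\widetilde D_i})\big)_i\in(\Z/\ell)^r\,.$$
It suffices to show that if $o(\Gamma)=0$, then $\Gamma$ vanishes in $Q(\Sigma\smallsetminus D,\alpha)$.

Let $H$ be an ample divisor disjoint from $B$, and put $\Gamma_n=\Gamma+\ell nH$ with $n$ large. By Chebotarev's theorem for function fields \cite[Chapter 9]{Ro}, every ray class of large enough degree contains a closed point. So there are closed points $P_i\in\widetilde D_i$, not above $B$, and functions $u_i\equiv1\bmod\mathfrak m$, with
$$\Gamma_n|_{\widetilde D_i}+\dv(u_i)=P_i\,.$$
Since $o(\Gamma_n)=0$, we have $\chi_i(P_i)=0$. By the choice of $\mathfrak m$, the $u_i$ define a rational function on $D$ which is regular and invertible at $B$. Outside $B$ the curve $D$ is smooth. So this function is a section of $\cO(\Gamma_n)|_D$ vanishing exactly at the points $P_i$. As $H^1(\Sigma,\cO(\Gamma_n-D))=0$ for large $n$, it lifts to a section $s$ of $\cO(\Gamma_n)$.

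Let $x$ be a closed point of $\dv(s)$ and let $\Sigma_x^h$ be the henselization of $\Sigma$ at $x$. We claim that $\alpha$ vanishes on $\Sigma^h_x\smallsetminus D$. Either $x\notin D$, or $x=P_i$ and the residue $\chi_i$ dies on the henselization. In both cases $\alpha$ extends to $\Sigma^h_x$ by purity. But $\Br(\Sigma^h_x)=0$, since the residue field is finite. This proves the claim.

Hence, for each component $C$ of $\dv(s)$, the class $\alpha$ vanishes in every completion of the function field of $C$. By the Hasse principle for the Brauer group, $C$ is split. Since $\Gamma$ is linearly equivalent to $\dv(s)-\ell nH$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Qfinite}]
By \eqref{locQ} and noetherian induction, we may assume that $S$ is integral and affine, and shrink it at will. Apply (G) to a projective closure of $S$. After shrinking $S$, we get a finite flat morphism $U\to S$ of degree prime to $\ell$, where $U$ is an affine open subset of a smooth projective geometrically integral variety $Y$ over a finite field $\F$. The map $Q(U,\alpha)\to Q(S,\alpha)$ is surjective. The complement $D=Y\smallsetminus U$ is a divisor. Let $r$ be the number of its geometric irreducible components. We show that any finite family of integral curves $C_j\subset U$ spans a subspace of $Q(U,\alpha)$ of dimension at most $r$.

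Let $\Gamma$ be the disjoint union of the smooth projective models of the $C_j$. Embed it in $\PP^N$ for some $N\geq3$. Together with the natural map $\Gamma\to Y$, this makes $\Gamma$ a smooth closed curve in $Y\times\PP^N$, which meets $D\times\PP^N$ in a finite set.

Work over an $\ell$-closure of $\F$, which is infinite. Cut $Y\times\PP^N$ successively by general hypersurfaces of large degree containing $\Gamma$, until a surface $\Sigma$ is reached. A general section of large degree containing a smooth curve, in a smooth projective variety of dimension at least $3$, is smooth \cite[Theorem 7]{AK}. So $\Sigma$ is smooth.

At each stage, let $\Delta$ be a geometric component of the trace of $D\times\PP^N$ on the variety being cut. It has dimension at least $2$, and the linear system embeds $\Delta\smallsetminus\Gamma$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, the section of $\Delta\smallsetminus\Gamma$ is irreducible. So is the section of $\Delta$, because its components have positive dimension and $\Delta\cap\Gamma$ is finite. Hence $D_\Sigma=\Sigma\cap(D\times\PP^N)$ is a curve with at most $r$ components.

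The surface $\Sigma$ is defined over a finite extension $\F'/\F$ of degree prime to $\ell$. The image of the push-forward $Q(\Sigma\smallsetminus D_\Sigma,\alpha)\to Q(U,\alpha)$ contains the classes $[\F':\F]\,C_j$, hence the classes $C_j$. It has dimension at most $r$ by Proposition \ref{surface}.
\end{proof}

\section{Finiteness theorems}

\subsection{The cokernel of a push-forward}

\begin{theo}\label{coker}
Let $W\to S$ be a proper morphism of schemes of finite type over a finite field. If all its fibres have finite height, then the group
$$C(W/S):=\mathrm{Coker}\big(\CH_1(W)\to\CH_1(S)\big)\loc$$
is finite.
\end{theo}

\begin{proof}
For $T\subset S$ closed with complement $U$, the sequence
$$C(W_T/T)\to C(W/S)\to C(W_U/U)\to0$$
is exact. Stratifying $S$ by regular integral subschemes and using Lemma \ref{height}(3), we may assume that all fibres have height at most some integer $r$. We argue by induction on $r$, for all $W\to S$ at once. If $r=0$, every integral curve in $S$ is the birational image of a curve in $W$, so $C(W/S)=0$.

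Let $r>0$. By noetherian induction we may assume $S$ integral and shrink it at will. Take a tower of length $r$ over which the generic fibre has a point. After shrinking $S$, its first step is the function field of a \emph{regular} integral scheme $S'$, proper over $S$, of one of two kinds.
\begin{itemize}
\item The morphism $S'\to S$ is finite flat of degree prime to $\ell$. Then $C(S'/S)=0$.
\item The scheme $S'$ is the Severi--Brauer scheme of an Azumaya algebra of degree $\ell$, with class $\alpha$. Every fibre has a zero-cycle of degree $\ell$, and split curves lift to $S'$. So $C(S'/S)$ is a quotient of $Q(S,\alpha)$, which is finite by Theorem \ref{Qfinite}.
\end{itemize}
The generic fibre of $W'=W\times_SS'\to S'$ has height at most $r-1$. By Lemma \ref{height}(3), so do all its fibres. Hence $C(W'/S')$ is finite by induction. It follows that $C(W'/S)$ is finite, and so is its quotient $C(W/S)$.
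\end{proof}

\begin{cor}\label{corcoker}
Let $f:Z\to Y$ be a proper morphism of $k$-schemes of finite type, with $Y$ smooth and integral.
\begin{itemize}
\item If the generic fibre has finite height, then the cokernel of $f_*:\CH_0(Z)\loc\to\CH_0(Y)\loc$ is finite.
\item If the generic fibre has a point over every small extension of $k(Y)$, for instance if it contains a homogeneous space of a connected linear group, then the cokernel of $f_*:\CH_0(Z)\to\CH_0(Y)$ is finite up to $p$-torsion.
\end{itemize}
\end{cor}

\begin{proof}
Spread $f$ out to a proper morphism $\mathcal Z\to\mathcal Y$, where $\mathcal Y$ is smooth over a smooth curve with function field $k$. All its fibres have finite height, by Lemma \ref{height}(3). Since $\CH_1(\mathcal Y)\to\CH_0(Y)$ is surjective and compatible with push-forward, the first point follows from Theorem \ref{coker}.

In the second case the first point applies to every $\ell\neq p$, by Lemma \ref{closure}. Moreover the cokernel is killed by the degree of any closed point of the generic fibre.
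\end{proof}

\subsection{Correspondences that vanish over small fields}

Let $T$ and $X$ be smooth projective varieties over a field $K$, with $T$ integral, and let $\Gamma\in\CH^{\dim X}(T\times X)$. We write $\Gamma_\eta\in\CH_0(X_{K(T)})$ for the restriction of $\Gamma$ to the generic point of $T$. If $m\Gamma_\eta=0$, then $m\Gamma$ is represented by a cycle supported on $B\times X$ for some closed $B\subsetneq T$. In that case $m\Gamma$ acts as zero on $\CH_0(T)$, because zero-cycles can be moved off $B$.

\begin{prop}\label{corr}
Suppose that $\Gamma_\eta$ vanishes in $\CH_0(X_F)[1/p]$ for every small field $F\supset K(T)$.
\begin{enumerate}
\item If $K$ is a global function field, then $\Gamma_*\CH_0(T)$ is finite up to $p$-torsion.
\item If $K$ is finite, then $(\Gamma_*\CH_1(T))[1/p]$ is a finitely generated $\Z[1/p]$-module.
\end{enumerate}
\end{prop}

\begin{proof}
Taking $F$ algebraically closed, we see that $\Gamma_\eta$ is a torsion class. Now fix $\ell\neq p$. By Lemma \ref{closure}, there are an integer $m$ prime to $\ell$ and a tower $E$ over $K(T)$ in which $m\Gamma_\eta$ dies. Choose a projective model of $E$ mapping to $T$, and apply (G) to it. We obtain a morphism $\pi:T'\to T$, where $T'$ is smooth and projective over a finite extension $K'$ of $K$, and the function field of $T'$ is again a tower over $K(T)$. So the generic fibre of $\pi$ has finite height. The pull-back $\Gamma'$ of $\Gamma$ to $T'\times_{K'}X_{K'}$ satisfies $m\Gamma'_\eta=0$.

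(1) We have $m\Gamma_*\pi_*=0$ on $\CH_0(T')$, and $\pi_*$ has finite cokernel in $\CH_0(T)\loc$ by Corollary \ref{corcoker}. Hence $(\Gamma_*\CH_0(T))\loc$ is finite. This holds for every $\ell\neq p$, and $\Gamma_*\CH_0(T)$ has finite exponent because $\Gamma_\eta$ is torsion.

(2) By Lemma \ref{height}(3) and Theorem \ref{coker}, $\pi_*$ has finite cokernel in $\CH_1(T)\loc$. The class $m\Gamma'$ is a combination of integral subvarieties $\Gamma_j$ whose images $B_j\subset T'$ have codimension $c_j\geq1$. Apply (G) to get $B'_j\to B_j$ of degree $d_j$ prime to $\ell$. Then $d_j\Gamma_j$ is the push-forward of a cycle on $B'_j\times X$. By the projection formula, its action on $\CH_1(T')$ factors through $\CH_{1-c_j}(B'_j)$. This group is zero if $c_j\geq2$. If $c_j=1$, it is the Chow group of zero-cycles of a smooth projective variety over a finite field, which is finitely generated \cite{KS}. Therefore, putting $I=\Gamma_*\CH_1(T)$, the $\Z\loc$-module $I\loc$ is finitely generated.

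The same argument, applied on $T$ itself to the torsion class $\Gamma_\eta$, shows that $nI$ is finitely generated for some $n\geq1$. Generators of $nI$, together with generators of $I\loc$ for the finitely many $\ell\neq p$ dividing $n$, generate $I[1/p]$.
\end{proof}

\subsection{The criterion}

\begin{defi}
A smooth projective geometrically integral variety $X$ over a field $K$ has \emph{property \textup{(V)}} if $A_0(X_F)[1/p]=0$ for every small field $F\supset K$.
\end{defi}

\begin{theo}\label{criterion}
If a $k$-variety $X$ has property \textup{(V)}, then $A_0(X)$ is finite up to $p$-torsion.
\end{theo}

\begin{proof}
Let $z_0$ be a zero-cycle of degree $d>0$ on $X$, and let $\Gamma=d\,\Delta_X-X\times z_0$. This correspondence acts on $A_0(X)$ as multiplication by $d$, and $\Gamma_\eta$ is torsion by (V). So $A_0(X)$ has finite exponent. It remains to prove that $A_0(X)\loc$ is finite for each $\ell\neq p$. For this we may replace $k$ by a finite extension of degree prime to $\ell$.

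Let $k_\ell$ be an $\ell$-closure of $k$, and let $N$ be the least degree of a closed point of $X_{k_\ell}$. We may assume that $X$ has a closed point $x_0$ of degree $N$. Let $\mathcal H$ be the Hilbert scheme of subschemes of length $N$ of $X$. Its universal subscheme is finite and flat over $\mathcal H$, so it defines a homomorphism
$$\gamma:\CH_0(\mathcal H)\to A_0(X),\qquad t\mapsto N_{k(t)/k}\big([Z_t]-x_0\big)\,.$$

We claim that $\gamma\otimes\Z\loc$ is surjective. Let $x$ be a closed point of $X_{k_\ell}$. Its degree is a power of $\ell$ and is at least $N$. So its residue field has degree $N$ over some intermediate field $k_1$, and $x$ is the push-forward of a closed point of degree $N$ of $X_{k_1}$. Descending to a finite level, we see that a prime-to-$\ell$ multiple of any zero-cycle on $X$ has the form $\sum n_t\,N_{k(t)/k}[Z_t]$. If the degree is zero, this sum equals $\gamma(\sum n_t\,t)$. This proves the claim.

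We now show, by induction on the dimension, that $\gamma(\CH_0(T))\loc$ is finite for every integral closed $T\subset\mathcal H$. Take $T'\to T$ as in (G), with $T'$ smooth over $k'$. The pull-back of the universal subscheme, minus $T'\times x_0$, is a correspondence from $T'$ to $X_{k'}$ whose generic cycle has degree zero. By (V) and Proposition \ref{corr}(1), the image of $\CH_0(T')\loc$ in $A_0(X)\loc$ is finite. Finally, $\CH_0(T)\loc$ is generated by the image of $\CH_0(T')\loc$ and by the cycles on the proper closed subset over which $T'\to T$ is not finite flat.
\end{proof}

There is also a relative statement, in which nothing is assumed about the base.

\begin{theo}\label{relative}
Let $f:Z\to Y$ be a morphism of smooth projective integral varieties over a field $K$. Suppose that its generic fibre $V$ has property \textup{(V)} and has a zero-cycle of degree $1$.
\begin{itemize}
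\item If $K$ is a global function field, then $f_*:\CH_0(Z)\to\CH_0(Y)$ is split surjective, and its kernel is finite up to $p$-torsion.
\item If $K$ is finite, then $f_*:\CH_1(Z)[1/p]\to\CH_1(Y)[1/p]$ is split surjective, and its kernel is a finitely generated $\Z[1/p]$-module. In particular $\CH_1(Z)[1/p]$ is finitely generated if $\dim Y\leq2$.
\end{itemize}
\end{theo}

\begin{proof}
The closure in $Y\times Z$ of a zero-cycle $z_0$ of degree $1$ on $V$ is a correspondence $s$ from $Y$ to $Z$ with $f\circ s=\Delta_Y$. So $f_*$ is split surjective, and its kernel is the image of $\Gamma=\Delta_Z-s\circ f$. The class $\Gamma_\eta$ is the image of $\delta-z_0\in A_0(V_{K(Z)})$, where $\delta$ is the generic point of $V$. Hence Proposition \ref{corr} applies. For the last assertion, recall that the Picard group of a smooth projective surface over a finite field is finitely generated.
\end{proof}

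\section{Zero-cycles on homogeneous spaces}\label{homog}

In this section we verify property (V) for the varieties of the introduction. By passing to an $\ell$-closure, it suffices to show that $A_0(X_F)\loc=0$ when $F$ is small and $\ell$-special. \emph{We fix such a field $F$.} Its finite extensions are again small and $\ell$-special. A \emph{curve} is now a smooth projective connected $F$-curve.

\subsection{Torsors under a finite $\ell$-group}

Let $P$ be a finite \'etale $F$-group and $M$ a $\Z\loc$-module. We consider functions $\varphi$ that assign an element $\varphi(F',\xi)\in M$ to each finite extension $F'/F$ and each $\xi\in H^1(F',P)$, subject to the following conditions.
\begin{itemize}
\item[(R1)] For each $F$-embedding $F'\subset F''$, we have $\varphi(F'',\xi_{F''})=[F'':F']\,\varphi(F',\xi)$.
\item[(R2)] Let $C$ be a curve, $g\in F(C)^*$, and $\xi$ a $P$-torsor on a dense open subset $C^\circ$ containing the zeros and poles of $g$. Then
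$$\sum_{c\in C^\circ}\ord_c(g)\,\varphi(F(c),\xi(c))=0\,.$$
\end{itemize}

\begin{rem}\label{reduction}
Assume (R1). Let $C'\to C$ be a finite cover, and let $g'\in F(C')^*$ be a unit above $C\smallsetminus C^\circ$. Then the sum in (R2) for $(C,N_{C'/C}(g'),\xi)$ equals the sum for $(C',g',\xi_{C'})$. By Lemma \ref{norms}, to check (R2) for a given $(C,\xi)$, we may therefore pass to finite covers of $C$ over whose function fields a chosen $F(C)$-scheme of finite height has a point.
\end{rem}

\begin{prop}\label{constant}
If the order of $P$ is a power of $\ell$ and $\varphi$ satisfies \textup{(R1)} and \textup{(R2)}, then $\varphi(F',\xi)$ does not depend on $\xi$.
\end{prop}

\begin{proof}
We argue by induction on the order of $P$. If $P\neq1$, it has a central $F$-subgroup isomorphic to $\mu_\ell$, because the Galois group is pro-$\ell$. Put $\ov P=P/\mu_\ell$. The map $H^1(F',P)\to H^1(F',\ov P)$ is surjective, and its fibres are the orbits of $H^1(F',\mu_\ell)=F'^*/F'^{*\ell}$.

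The function $\varphi$ is constant on these orbits. Indeed, let $a\in F'^*$ with $a\neq1$. Apply (R2) on $\PP^1_{F'}$ to the function $(t-a)/(t-1)$ and to the twist of the constant torsor $\xi$ by the Kummer class of $t$. So $\varphi$ comes from a function $\ov\varphi$ for $\ov P$, which satisfies (R1). It remains to check that $\ov\varphi$ satisfies (R2).

Let $\ov\xi$ be a $\ov P$-torsor on $C^\circ$. The obstruction to lifting it to $P$ lies in $H^2(C^\circ,\mu_\ell)$. Its image in $\Br(F(C))$ is the class of a Severi--Brauer variety, which has finite height by Lemma \ref{closure}. By Remark \ref{reduction}, we may assume that this image is zero. The obstruction then comes from $\mathrm{Pic}(C^\circ)/\ell$, so it vanishes on a neighbourhood of the zeros and poles of $g$. There $\ov\xi$ lifts to a $P$-torsor, and (R2) for $\varphi$ gives the required relation.
\end{proof}

\subsection{The case of homogeneous spaces}

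\begin{theo}\label{homV}
Compactified homogeneous spaces have property \textup{(V)}.
\end{theo}

\begin{proof}
We work over $F$. Let $X^\circ\subset X$ be a dense open subset that is homogeneous under a smooth connected linear group $G$. By (S), there is a point $x_0\in X^\circ(F)$. Zero-cycles can be moved into $X^\circ$, and the argument below applies over every finite extension of $F$. So it suffices to show that each $x\in X^\circ(F)$ has the same class as $x_0$ in $M=\CH_0(X)\loc$.

\emph{Reduction to a finite stabilizer.} Let $H$ be the reduced stabilizer of $x_0$, and let $\Gamma_F$ be the absolute Galois group. Write $x=gx_0$ with $g\in G(\ov F)$. Then $\sigma\mapsto g^{-1}\sigma(g)$ is a cocycle with values in $H(\ov F)$. There is a finite $\Gamma_F$-stable subgroup $\Phi\subset H(\ov F)$ that meets every component of $H$ \cite{Br}. By (S), the map $H^1(F,\Phi)\to H^1(F,H)$ is surjective. After modifying $g$, our cocycle therefore defines a section $s$ of $\Phi\rtimes\Gamma_F\to\Gamma_F$.

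A Sylow pro-$\ell$-subgroup of $\Phi\rtimes\Gamma_F$ containing $\Gamma_F$ has the form $P\rtimes\Gamma_F$, where $P\subset\Phi$ is a $\Gamma_F$-stable $\ell$-group. The pro-$\ell$-group $s(\Gamma_F)$ is conjugate into it. The conjugating element can be taken in $\Phi$, since $\Phi\rtimes\Gamma_F=\Phi\cdot s(\Gamma_F)$. So we may assume that the cocycle takes values in $P$. Then $x$ and $x_0$ are images of $F$-points under the natural morphism $\rho:G/P\to X$.

\emph{Construction of a function $\varphi$.} Let $F'/F$ be finite and $\xi\in H^1(F',P)$. As $H^1(F',G)=1$, the torsor $\xi$ is the fibre of $G\to G/P$ over some $y\in(G/P)(F')$, which is unique up to the action of $G(F')$. Let $\varphi(F',\xi)\in M$ be the push-forward of the class of the $F'$-point $\rho(y)$.

This does not depend on $y$, because all points of $G(F')$ are $R$-equivalent. To see this, note that $G$ has a Borel subgroup over $F'$ by (S). So $G(F')$ is generated by the points of split unipotent subgroups and of a maximal torus $T$. By \cite{CTS}, $T(F')/R$ is the first cohomology group of a torus, and this group vanishes over a small field.

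Condition (R1) is clear. For (R2), let $\xi$ be a $P$-torsor on $C^\circ$. The generic fibre of the induced $G$-torsor has finite height, by (S) and Lemma \ref{closure}. By Remark \ref{reduction}, we may assume that this $G$-torsor is generically trivial. Over a semilocal Dedekind domain, a generically trivial torsor under a reductive group is trivial \cite{Gu}. The same holds for $G$, whose unipotent radical is split. Hence, near the zeros and poles of the given function, $\xi$ is the pull-back of $G\to G/P$ along some morphism to $G/P$. The composite with $\rho$ extends to a morphism $C\to X$. The sum in (R2) is the push-forward of a principal divisor along this morphism, so it is zero.

By Proposition \ref{constant}, the classes of $x$ and $x_0$ in $M$ agree.
\end{proof}

\subsection{Cubic hypersurfaces and iterated fibrations}\label{others}

By a theorem of Colliot-Th\'el\`ene \cite{CT83}, the group $A_0$ of a smooth projective geometrically rational surface over a small field is zero. Such surfaces thus have property (V).

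\begin{prop}\label{cubicV}
A smooth cubic hypersurface $X$ of dimension at least $2$ has property \textup{(V)}.
\end{prop}

\begin{proof}
We work over $F$. Let $h$ be the class of the intersection of $X$ with a line. We first show that the following classes $z$ vanish in $A_0(X)\loc$: the difference $x-x'$ of two rational points, and the class $x-h$ for a closed point $x$ of degree $3$.

In either case the points involved form an element of $X(L)$, where $L$ is an \'etale $F$-algebra of degree $2$ or $3$. By Bertini's theorem, a general pair or triple of points of $X$ is linearly independent and lies in a $\PP^3$ that cuts out a smooth cubic surface. The Weil restriction $R_{L/F}(X_L)$ is smooth and geometrically integral. So our $F$-point on it lifts to an $F[[t]]$-point whose generic point is general in this sense. The admissible spaces $\PP^3$ form a non-empty open subset of a Grassmannian, so one of them is defined over $F((t))$. Thus $z$ is the specialization of a class $z(t)$ of degree zero supported on a smooth cubic surface over $F((t))$.

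The field $\bigcup_nF((t^{1/\ell^n}))$ is henselian, with residue field $F$ and $\ell$-divisible value group. Its $\ell$-closure is therefore small. By the case of surfaces, a prime-to-$\ell$ multiple of $z(t)$ vanishes over some $F((t^{1/\ell^n}))$. By specialization \cite[20.3]{Fu}, $z$ vanishes in $A_0(X)\loc$.

If $X(F)\neq\emptyset$, apply the first case over all finite extensions of $F$. If $X(F)=\emptyset$, then $\ell=3$, since $h$ has degree $3$. Every closed point is then the push-forward of a closed point of degree $3$ over a finite extension of $F$. By the second case, $h$ generates $\CH_0(X)\loc$.
\end{proof}

\begin{prop}\label{fibV}
Let $f:Z\to Y$ be a morphism of smooth projective geometrically integral varieties, whose fibres over a dense open subset $U\subset Y$ are compactified homogeneous spaces. If $Y$ has property \textup{(V)}, then so does $Z$.
\end{prop}

\begin{proof}
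We work over $F$. Let $z$ be a zero-cycle of degree zero on $Z$, supported over $U$. After multiplying $z$ by an integer prime to $\ell$, the cycle $f_*z$ is rationally equivalent to zero on $Y$.

We use Chow's moving lemma for Bloch's cycle complex of a smooth projective variety \cite[Part I, II.3.5.14]{Le}: the cycles that meet properly the product of $Y\smallsetminus U$ with each face form a quasi-isomorphic subcomplex. It follows that
$$f_*z=\sum_i\nu_{i*}\,\dv(g_i)\,,$$
where the $\nu_i:C_i\to Y$ are morphisms from curves, and each $g_i$ is a non-constant function whose zeros and poles map into $U$.

The generic fibre of $Z\times_YC_i\to C_i$ has finite height, by (S) and Lemma \ref{closure}. Apply Lemma \ref{norms} to it, with $B=C_i\smallsetminus\nu_i^{-1}(U)$. We get an integer $m$ prime to $\ell$, curves $C_{ij}\to Z$ lying over $C_i$, and functions $g_{ij}$, such that the image $z'$ in $Z$ of $\sum\dv(g_{ij})$ is supported over $U$ and satisfies $f_*z'=mf_*z$ as a cycle. Then $mz-z'$ is a sum of zero-cycles of degree zero in fibres over closed points of $U$. These vanish in $\CH_0(Z)\loc$ by Theorem \ref{homV}, and $z'$ is rationally equivalent to zero.
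\end{proof}

\begin{proof}[Proof of the theorem of the introduction]
In the three cases $X$ has property (V), by Theorem \ref{homV} and Propositions \ref{cubicV} and \ref{fibV}. So Theorem \ref{criterion} applies.

For the last assertion, recall that a dominant generically finite rational map of degree $d$ from a projective space to $X$ forces $dA_0(X)=0$. In odd characteristic, a smooth cubic hypersurface that contains a line admits such a map with $d=2$. The lines on a smooth cubic surface section of $X$ form an \'etale $k$-scheme of degree $27$. Restriction and corestriction give $54\,A_0(X)=0$. So there is no $p$-torsion when $p\geq5$.
\end{proof}

\noindent\textbf{Examples.} In each of the following cases $A_0(X)$ is killed by an integer prime to $p$, so $\CH_0(X)$ is finitely generated.
\begin{itemize}
\item $X$ is a smooth compactification of $\mathrm{SL}_n/H$, where $H$ is any finite $k$-group of order prime to $p$.
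\item $X$ is a smooth compactification of a torus split by an extension of degree prime to $p$.
\item $X$ is a smooth projective quadric bundle of positive relative dimension over $\PP^n_k$ with $p$ odd, or a Severi--Brauer bundle over $\PP^n_k$ whose generic index is prime to $p$.
\end{itemize}
Over a finite field, Theorem \ref{relative} shows that $\CH_1(Z)[1/p]$ is finitely generated for every smooth projective $Z$ fibred over a surface, if the generic fibre has a rational point and is a compactified homogeneous space or a smooth cubic hypersurface of dimension at least $2$.

\subsection{Comparison with earlier results}\label{comparison}

\subsubsection{Global fields}
The finiteness of $A_0$ for rational surfaces (\cite{Bl}, \cite{CT83}) uses the fact that zero-cycles on a surface have codimension $2$, where $K_2$ is available. The results of Colliot-Th\'el\`ene--Skorobogatov \cite{CTSk}, Parimala--Suresh \cite{PS} and Frossard \cite{Fr} on quadric and Severi--Brauer fibrations use an explicit description of the relative Chow group over a curve. Here neither the dimension of the variety nor that of the base is restricted. For cubic hypersurfaces of large dimension over $C_2$ fields, Madore \cite{Ma} proved that $A_0$ vanishes. For one-cycles over finite fields, Koll\'ar--Tian \cite{KT} and Tian \cite{Ti} study algebraic equivalence and the cycle class map by deforming curves, which is a different method. We know of no finiteness theorem in the literature covering all homogeneous spaces, all cubic hypersurfaces, or all conic bundles over $\PP^n$, over a global function field.

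\subsubsection{Local fields}
Colliot-Th\'el\`ene \cite{CT05} proved that, for a compactification of a linear group over a $p$-adic field, $A_0$ is finite up to a $p$-group of finite exponent. Saito and Sato \cite{SS} obtained a general finiteness theorem prime to the residue characteristic. Koll\'ar and Szab\'o \cite{KSz} proved that $A_0$ vanishes in the case of good separably rationally connected reduction. These results bound the image of $A_0(X)$ in the local groups. Theorem \ref{criterion} also bounds the kernel.

\subsubsection{Origins of the method}
Proposition \ref{surface} is a geometric form of Salberger's device \cite{Sa}, which replaces a zero-cycle by a well-chosen point in a large linear system. The towers of Lemma \ref{closure} follow Merkurjev's construction \cite{Me}. The use of the generic cycle in Proposition \ref{corr} goes back to Bloch and Srinivas \cite{BS}. Lemma \ref{norms} is a version, with conditions at finitely many places, of a transfer principle of Izquierdo and Lucchini Arteche \cite{ILA}. The passage to Sylow subgroups of the stabilizer in order to study zero-cycles appears in \cite{HW}.

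\begin{rem}\label{limits}
The proof of Theorem \ref{Qfinite} needs a regular \emph{proper} model, up to an alteration of degree prime to $\ell$. Gabber's theorem provides one only where $\ell$ is invertible. For this reason the argument does not apply to $\ell=p$. Nor does it apply to number fields, which always have places above $\ell$. We also do not know whether the hypothesis of a zero-cycle of degree $1$ can be removed from Theorem \ref{relative}.
\end{rem}

\begin{thebibliography}{CTSk}

\bibitem[AK]{AK} A. Altman and S. Kleiman, Bertini theorems for hypersurface sections containing a subscheme, \emph{Comm. Algebra} 7 (1979).

\bibitem[Bl]{Bl} S. Bloch, On the Chow groups of certain rational surfaces, \emph{Ann. Sci. \'Ec. Norm. Sup.} 14 (1981).

\bibitem[BS]{BS} S. Bloch and V. Srinivas, Remarks on correspondences and algebraic cycles, \emph{Amer. J. Math.} 105 (1983).

\bibitem[BD]{BD} M. Borovoi and C. Demarche, Manin obstruction to strong approximation for homogeneous spaces, \emph{Comment. Math. Helv.} 88 (2013).

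\bibitem[Br]{Br} M. Brion, On extensions of algebraic groups with finite quotient, \emph{Pacific J. Math.} 279 (2015).

\bibitem[CT83]{CT83} J.-L. Colliot-Th\'el\`ene, Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces, \emph{Invent. Math.} 71 (1983).

\bibitem[CT05]{CT05} J.-L. Colliot-Th\'el\`ene, Un th\'eor\`eme de finitude pour le groupe de Chow des z\'ero-cycles d'un groupe alg\'ebrique lin\'eaire sur un corps $p$-adique, \emph{Invent. Math.} 159 (2005).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, La $R$-\'equivalence sur les tores, \emph{Ann. Sci. \'Ec. Norm. Sup.} 10 (1977).

\bibitem[CTSk]{CTSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, Groupe de Chow des z\'ero-cycles sur les fibr\'es en quadriques, \emph{$K$-Theory} 7 (1993).

\bibitem[De]{De} C. Demarche, Une formule pour le groupe de Brauer alg\'ebrique d'un torseur, \emph{J. Algebra} 347 (2011).

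\bibitem[Fr]{Fr} E. Frossard, Groupe de Chow de dimension z\'ero des fibrations en vari\'et\'es de Severi--Brauer, \emph{Compositio Math.} 110 (1998).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[Gu]{Gu} N. Guo, The Grothendieck--Serre conjecture over semilocal Dedekind rings, \emph{Transform. Groups} 27 (2022).

\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem[IT]{IT} L. Illusie and M. Temkin, Expos\'e X: Gabber's modification theorem (log smooth case), \emph{Ast\'erisque} 363--364 (2014).

\bibitem[ILA]{ILA} D. Izquierdo and G. Lucchini Arteche, Homogeneous spaces, algebraic $K$-theory and cohomological dimension of fields, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

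\bibitem[KS]{KS} K. Kato and S. Saito, Unramified class field theory of arithmetical surfaces, \emph{Ann. of Math.} 118 (1983).

\bibitem[KSz]{KSz} J. Koll\'ar and E. Szab\'o, Rationally connected varieties over finite fields, \emph{Duke Math. J.} 120 (2003).

\bibitem[KT]{KT} J. Koll\'ar and Z. Tian, Stable maps of curves and algebraic equivalence of 1-cycles, \emph{Duke Math. J.} (2025).

\bibitem[Le]{Le} M. Levine, \emph{Mixed Motives}, Math. Surveys Monogr. 57, Amer. Math. Soc., 1998.

\bibitem[LW]{LW} Nguyen Manh Linh and T. Wang, Zero-cycles and the algebraic Brauer--Manin obstruction on homogeneous spaces, arXiv:2611.39009.

\bibitem[Ma]{Ma} D. Madore, \'Equivalence rationnelle sur les hypersurfaces cubiques de mauvaise r\'eduction, \emph{J. Number Theory} 128 (2008).

\bibitem[Me]{Me} A. S. Merkurjev, Simple algebras and quadratic forms, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 55 (1991).

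\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982).

\bibitem[PS]{PS} R. Parimala and V. Suresh, Zero-cycles on quadric fibrations: finiteness theorems and the cycle map, \emph{Invent. Math.} 122 (1995).

\bibitem[Ro]{Ro} M. Rosen, \emph{Number Theory in Function Fields}, Springer, 2002.

\bibitem[SS]{SS} S. Saito and K. Sato, A finiteness theorem for zero-cycles over $p$-adic fields, \emph{Ann. of Math.} 172 (2010).

\bibitem[Sa]{Sa} P. Salberger, Zero-cycles on rational surfaces over number fields, \emph{Invent. Math.} 91 (1988).

\bibitem[Se]{Se} J.-P. Serre, \emph{Cohomologie galoisienne}, 5th ed., Lecture Notes in Math. 5, Springer, 1994.

\bibitem[Ti]{Ti} Z. Tian, Local-global principle and integral Tate conjecture for certain varieties, \emph{J. Amer. Math. Soc.} (2025).

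\end{thebibliography}

\end{document}
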